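\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\bbE{{\mathbf E}}
\def\bbP{{\mathbf P}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\fD{{\mathfrak D}}
\def\eps{\varepsilon}
\def\cost{\mathop{\rm cost}}
\def\qed{\hfill $\square$}
\newcommand{\rel}[1]{\rightsquigarrow_{#1}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\pt}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}

\title{Smoothness of the limit shape for the frog model
with random initial configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the limit shape of the frog model on $\bbZ^d$, $d\ge2$, started
from an i.i.d.\ configuration with finite mean. We prove that the shape
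has no corners and no facets, except possibly on faces that touch the
boundary of the $\ell^1$ unit ball. When there is at most one particle
per site, no face touches it. The shape then has a $C^1$ boundary in every
dimension and is strictly convex in dimension two. The main tool is a
polynomial lower bound on the fluctuations of passage times, which also
holds in every dimension.
\\[.3cm] {\bf Keywords:} frog model, limit shape, differentiability,
strict convexity, fluctuations
\end{abstract}

\section{Introduction}
This paper is about the geometry of the region covered by the frog model
on $\bbZ^d$, $d\ge2$. Each site $x$ initially carries $\eta(x)$
particles, where the $\eta(x)$ are i.i.d.\ and not identically zero.
The particles at the origin are active and the others sleep. Active
particles perform independent discrete time simple random walks, and they
wake all the particles on the sites they visit.

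Alves, Machado and Popov~\cite{AMP} proved, for one particle per site,
that the visited region divided by time converges to a convex body~$\cA$.
Together with Ravishankar~\cite{AMPR} they extended this to random
configurations, and they pointed out that $\cA$ is hard to identify.
It always lies in the diamond $\fD=\{x:\|x\|\le1\}$, where $\|\cdot\|$ is
the $\ell^1$ norm. It has flat pieces on $\partial\fD$ when every site has
many particles~\cite{AMP}, and it equals $\fD$ when $\eta$ has very heavy
tails~\cite{AMPR}. Later work gave a continuous time shape
theorem~\cite{RS}, concentration bounds~\cite{K}, a sublinear upper bound
on the variance~\cite{CN}, large deviations~\cite{CKN2}, and the dependence
of $\cA$ on the density~\cite{CKN1,FK}. We know of no result that excludes
corners of $\cA$, or even shows that $\cA$ is not a polytope.

The same questions are classical in first-passage percolation. There,
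Durrett and Liggett~\cite{DL} found flat edges, and Auffinger and
Damron~\cite{AD} proved differentiability at their endpoints. A recent
manuscript of OpenAI~\cite{OAI} proves that the planar shape is
differentiable for Gamma weights and strictly convex for exponential
weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS} carried
the differentiability proof over to planar last-passage percolation with
general weights. These arguments are two-dimensional. So is the
logarithmic lower bound on the variance of Newman and Piza~\cite{NP}.

We now fix the notation. Let $t(x,y)$ be the first time at which one of the
walks attached to the particles of $x$ visits $y$, and let
\[
T(x,y)=\inf\Big\{\sum_{i=1}^k t(x_{i-1},x_i):\ x_0=x,\ x_k=y\Big\}.
\]
For $a\in\bbR^d$ let $a^*$ be the occupied site nearest to
$\lfloor a\rfloor$, with ties broken lexicographically, and put
$T^*(a,b)=T(a^*,b^*)$. By~\cite{AMPR} there is a norm $\mu\ge\|\cdot\|$
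such that $T^*(0,nx)/n\to\mu(x)$ and $\cA=\{\mu\le1\}$.
A {\it supporting functional\/} is a linear function $h$ with
$\max_\cA h=1$. Its {\it face\/} is $F_h=\{x\in\cA:h(x)=1\}$, and we say
that $h$ supports $\cA$ at the points of $F_h$. We call $h$
{\it unsaturated\/} if $F_h\cap\partial\fD=\emptyset$.

Our main result is the following.

\begin{thm}\label{main}
Let $d\ge2$ and $\bbE\eta(0)<\infty$, and let $h$ be an unsaturated
supporting functional. Then
\begin{itemize}
\item[\rm(i)] no other functional supports $\cA$ at any point of $F_h$;
\item[\rm(ii)] the face $F_h$ has dimension at most $d-2$.
\end{itemize}
\end{thm}

The flat pieces found in~\cite{AMP} show that some restriction on $h$ is
needed. The proof rests on a lower bound for fluctuations, which is of
independent interest.

\begin{thm}\label{fluct}
Under the same assumptions there is $c>0$ such that, for $u\in F_h$ and all
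large $n$,
\[
\inf_{a\in\bbR}\bbE\,|T^*(0,nu)-a|\ge n^c .
\]
\end{thm}

For the most studied initial configurations, including one particle per
site, the restriction is void.

\begin{thm}\label{bern}
Let $d\ge2$, and suppose that $\eta(0)\le1$ a.s.\ or that $\bbE\eta(0)<1$.
Then $\cA\cap\partial\fD=\emptyset$. Consequently $\partial\cA$ is a $C^1$
hypersurface with no $(d-1)$-dimensional flat piece, and for $d=2$ the set
$\cA$ is strictly convex.
\end{thm}

We show that a corner or a facet would force the fluctuations to grow more
slowly than any power, contradicting Theorem~\ref{fluct}. Several ideas
here come from~\cite{OAI}. One is to exploit a corner through independent
parallel trials, joined along an extreme supporting functional
(Lemma~\ref{nogain}). Another is to count disjoint fast pieces of a long
geodesic. A third is to build cheap routes from a geodesic in an extreme
direction, with a spare route in case of failure (Step~6). The fluctuation
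estimate in~\cite{OAI} is a change of measure in a planar strip, and it
gives nothing in high dimension. It is replaced here by
Lemma~\ref{down}, a statement about down-sets in $\{0,1\}^n$. The other new
ingredient is the choice of cells of maximal volume in Step~4.

\section{Proofs}
\noindent{\it Proof of Theorems~\ref{main} and~\ref{fluct}.}

\step1 We begin with notation and two standard estimates. The positive
constants $C,c,\alpha$ may change from line to line. Unless a subscript
says otherwise, they depend only on $d$, the law of $\eta$ and the
functionals under consideration. Put
\[
\psi=\mu-h\ge0,\qquad X(a,b)=T^*(a,b)-h(b-a).
\]
Both $T^*$ and $X$ satisfy the triangle inequality.

A {\it chain\/} is a sequence of distinct occupied sites $x_0,\dots,x_k$.
Its {\it links\/} $(x_{i-1},x_i)$ have durations $t(x_{i-1},x_i)$, whose
sum is the duration of the chain. Its {\it excess\/} is the duration minus
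$h(x_k-x_0)$, and its {\it gain\/} is minus the excess. These quantities
depend only on the particles that start on the chain. A {\it geodesic\/}
is a chain of duration $T(x_0,x_k)$. A chain is {\it $L$-short\/} if every
link lasts at most $L$; each link then has excess at most $CL$ in absolute
value. Cutting whenever a gain $s$ has accumulated, and skipping one link,
we see that for $s\ge CL$
\begin{equation}\label{split}
\begin{array}{l}
\mbox{an $L$-short chain with gain at least $2ks$ contains}\\
\mbox{$k$ disjoint subchains, each with gain at least $s$.}
\end{array}
\end{equation}

Let $\tau(x)=\bbE T^*(0,x)$ for $x\in\bbZ^d$. We use the following
consequences of Kubota's tail and concentration bounds~\cite{K}, valid
when $\bbE\eta(0)<\infty$:
\begin{align}
\bbP[T^*(0,x)\ge s]&\le Ce^{-s^\alpha}\quad\mbox{for } s\ge C\|x\|,
\label{K1}\\
\bbP\big[|T^*(0,x)-\tau(x)|\ge\|x\|^{3/4}\big]&\le Ce^{-\|x\|^\alpha}.
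\label{K2}
\end{align}
The function $\tau$ is subadditive and $\tau(nx)/n\to\mu(x)$. Hence
$\tau\ge\mu$ and
\begin{equation}\label{mean}
\bbE X(a,b)\ge\psi(b-a)-C\ge-C\qquad\mbox{for all }a,b\in\bbR^d .
\end{equation}

\begin{lem}\label{unif}
There are random variables $\rho(a)=\rho(\lfloor a\rfloor)$ with
$\bbP[\rho(a)>s]\le Ce^{-s^\alpha}$ such that $\|a^*-a\|\le\rho(a)$, every
link from $a$ that belongs to a geodesic lasts at most $\rho(a)$, and, for
all $a,b$,
\[
|T^*(a,b)-\mu(b-a)|\le C\|b-a\|^{7/8}+\min\{\rho(a),\rho(b)\}.
\]
\end{lem}

\pf The assertion on $a^*$ is clear. Except for an error with stretched
exponential tails, we have $T^*(a,y)\le C\|y-a\|$ for all $y$,
by~(\ref{K1}). Up to a similar error, all walks from $a$ are within
$s^{2/3}$ of $a$ at every time $s$, because $\bbE\eta(0)<\infty$. A link of a
geodesic with duration $s$ therefore satisfies $s\le Cs^{2/3}$ up to such
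an error. This gives the assertion on links.

The last assertion follows from (\ref{K1}), (\ref{K2}) and a union bound,
once we know that $\tau(x)\le\mu(x)+Cn^{7/8}$ for $n=\|x\|$ large. For this
we use the method of Alexander~\cite{Al}, in the form given by
Tessera~\cite{Te}. With probability close to one, the geodesic from $0^*$
to $(nx)^*$ lasts at most $\tau(nx)+n^{3/2}$ and splits into at most
$Cn^{3/2}$ pieces, each of duration at most $2n^{1/2}$. Moreover,
by~(\ref{K2}), each piece lasts at least $\tau(x_i)-Cn^{3/8}$, where $x_i$
is its displacement. Thus $\sum\tau(x_i)\le\tau(nx)+Cn^{15/8}$. By
Carath\'eodory's theorem, $n^{-1}\sum(x_i,\tau(x_i))$ is a nonnegative
combination of $d+1$ of the vectors $(x_i,\tau(x_i))$. Rounding the
coefficients down and using subadditivity, we get
$\tau(x)/n\le\tau(nx)/n^2+Cn^{-1/8}$. Iterating along $n,n^2,n^4,\dots$
proves the bound. \qed

\medskip
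The next lemma is a lattice animal bound, as in~\cite{CGGK}. Let $A_b$,
$b\in\bbZ^{d'}$, be events, each determined by the first finitely many steps
of the particles from finitely many sites. Let $\Xi(n)$ be the largest $k$
for which there are $b_1,\dots,b_k$, not necessarily distinct, such that
$\sum\|b_i-b_{i-1}\|\le n$ with $b_0=0$, and $A_{b_1},\dots,A_{b_k}$ are
witnessed by disjoint sets of sites.

\begin{lem}\label{animal}
If $0<\phi\le1$ and $\sup_b\bbP[A_b]\le\frac12(\phi/4e)^{d'}$, then
$\bbP[\Xi(n)\ge\phi n]\le2^{-\phi n}$.
\end{lem}

\pf For $k=\lceil\phi n\rceil$ there are at most
$2^{d'k}\binom{n+d'k}{d'k}\le(4e/\phi)^{d'k}$ sequences. Apply the
van den Berg--Kesten--Reimer inequality~\cite{BK,R} to each. \qed

\medskip
The bound is summable in $n$, so it also applies to a random $n$ that is
known to be large.

\step2 This step is the source of the polynomial fluctuations. Let $P$ be
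the product measure on $\{0,1\}^n$ with $P[\zeta_i=1]=p_0\le1/2$. Let $\cC$
be a nonempty {\it down-set}, that is, a set that is stable under turning
ones into zeros. Put $Q=P[\,\cdot\mid\cC]$, $|\zeta|=\sum\zeta_i$ and
$\cF_y=\sigma(\zeta_1,\dots,\zeta_y)$, and define
\[
Z_y(\zeta)=P[\cC\mid\cF_y](\zeta),\qquad
\Gamma_y(\zeta)=\log\frac{Z_y(\zeta)}{Z_y(0)} .
\]
Then $\Gamma_y$ is nonincreasing in $\zeta$, and $\Gamma_y\le0$.

\begin{lem}\label{down}
For $\beta\in(0,1]$ and $A>0$ there is $c>0$ such that the following holds
for all large $n$. If
\[
\sum_{y=0}^{n-1}Q[\zeta_{y+1}=1,\ \Gamma_y\ge-A\log n]\ge\beta n,
\]
then $E_Q\big||\zeta|-a\big|\ge n^c$ for every $a\in\bbR$.
\end{lem}

\pf The plan is to remove more and more ones without distorting $Q$ too
much. We shall see that the number removed can be doubled unless $\Gamma$
rises substantially, and $\Gamma$ can rise only by $A\log n$ in total.

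Put $\delta=\beta/10^4$ and $B=\lceil2/\delta\rceil$. We choose $U$ large in
terms of $A$ and $\beta$, and then an integer $m$ large in terms of $U$. Let
$k$ be the largest integer with $B^{k(m+1)}\le\sqrt n$. We ignore the fewer
than $\sqrt n$ coordinates beyond the last multiple of $B^{k(m+1)}$.
The {\it blocks\/} of level $j$ are the intervals $I=(a,b]$ with
$b-a=B^j$ and $a\in B^j\bbZ$. Put $M(I)=\max_{a\le y<b}\Gamma_y$. For random
variables $\xi_I$ indexed by the blocks of one level,
$\langle\xi_I\rangle$ denotes the average of $E_Q\xi_I$ over these blocks.

\pt1 A {\it $(t,H)$-move\/} in $I=(a,b]$ consists of a stopping time
$\sigma$ with values in $[a,b)\cup\{\infty\}$ and a kernel $K\ge0$ on
$\{0,1\}^n$ with the following properties.
\begin{itemize}
\item[(M1)] $K(\zeta,\zeta')>0$ only if $\sigma(\zeta)<\infty$ and $\zeta'$ is
obtained from $\zeta$ by removing $t$ ones in $(\sigma,b]$. The value does
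not depend on the common coordinates after $b$.
\item[(M2)] $o(\zeta):=\sum_{\zeta'}K(\zeta,\zeta')\le1$ and
$\sum_\zeta P(\zeta)K(\zeta,\zeta')\le P(\zeta')$.
\item[(M3)] On $\{\sigma<\infty\}$ we have $E_Q[o\mid\cF_\sigma]\ge\beta/2$
and $\max_{a\le y\le\sigma}\Gamma_y\ge H$.
\end{itemize}
We call $I$ {\it active\/} if $\sigma<\infty$, and write $w$ for the
indicator of this event. A jump of $K$ changes neither $\sigma$ nor the
coordinates up to $\sigma$, and it maps $\cC$ into $\cC$. For
$\zeta'\in\cC$ put
$\iota(\zeta')=\sum_\zeta Q(\zeta)K(\zeta,\zeta')/Q(\zeta')$. Then
\begin{equation}\label{io}
0\le o,\iota\le w,\qquad E_Q[\iota\mid\cF_a]=E_Q[o\mid\cF_a].
\end{equation}

We say that level $j$ is in {\it state\/} $(t,H,\lambda)$ if each of its
blocks has a $(t,H)$-move and $\langle w\rangle=\lambda$. At level $0$, declare
$(y,y+1]$ active if $Q[\zeta_{y+1}=1\mid\cF_y]\ge\beta/2$ and
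$\Gamma_y\ge-A\log n$, and let $K$ remove the one at $y+1$. By the
hypothesis, this gives a state $(1,-A\log n,\lambda)$ with
$\lambda\ge\beta/3$.

We claim that if level $j$ is in state $(t,H,\lambda)$, then level $j+m+1$
can be put in one of the states
\begin{itemize}
\item[(a)] $(t,H,\lambda')$ with $\lambda'\ge2\lambda$;
\item[(b)] $(t,H+Um,\lambda')$ with $\lambda'\ge\delta\lambda$;
\item[(c)] $(2t,H,\lambda')$ with $\lambda'\ge0.9\lambda$.
\end{itemize}

\pt2 Call the blocks of levels $j$, $j+m$ and $j+m+1$ {\it small},
{\it large\/} and {\it top}. In each top block, use the move of its first
active small block. A jump does not change which block is used, so this is
a move. If it does not give (a), then
\begin{equation}\label{dense}
\big\langle{\bf1}\{\mbox{the top block contains an active small block}\}
\big\rangle<2\lambda .
\end{equation}
Next, call a large block {\it tall\/} if $M\ge H+Um$. In each top block, use
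the first active small block to the right of its first tall block. This is
a $(t,H+Um)$-move. If it does not give (b), then the average probability
that a small block is active and lies in a tall block is at most
$\delta\lambda+2\lambda/B\le2\delta\lambda$. The second term accounts for
the first tall block, by~(\ref{dense}). From now on we assume both bounds,
and we prove (c).

\pt3 For a block $I$ of level between $j$ and $j+m$, let
$K_I,o_I,\iota_I,w_I$ be the averages of $K,o,\iota,w$ over the small blocks
in $I$. Let $J$ be the block of the next level that contains $I$; we call
$I$ a child of $J$. Summed over the $m$ levels $j,\dots,j+m-1$, the
quantities $\langle(o_I-o_J)^2+(\iota_I-\iota_J)^2\rangle$ telescope to at
most $2\lambda$. For an active small block in a large block that is not
tall, the increments $M(J)-M(I)\ge0$ along its ancestors add up to at most
$Um$. So at most $\delta m$ of them exceed $U/\delta$. Hence there is a level
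at which
\begin{equation}\label{level}
\langle(o_I-o_J)^2+(\iota_I-\iota_J)^2\rangle\le\frac{6\lambda}m,\qquad
\langle w_I{\bf1}\{M(J)-M(I)>U/\delta\}\rangle\le9\delta\lambda .
\end{equation}
Fix this level. Write $I=(a,b]$ and $J=(a',b']$. Let $I_1$ and
$I_B=(z,b']$ be the first and last children of $J$. In the rest of the
proof we discard the first child and the last two children of each $J$, so
that they contribute $0$ to $\langle\cdot\rangle$. By~(\ref{dense}), any three
children of each $J$ contribute at most $6\lambda/B\le3\delta\lambda$ to
$\langle w_I\rangle$.

Put $v=E_Q[o_I\mid\cF_a]$ and $\hat\iota=E_Q[\iota_I\mid\cF_z]$. The variable
$o_{I_1}$ is $\cF_a$-measurable, and by~(\ref{io})
\[
\hat\iota-o_I=E_Q[(\iota_I-\iota_{I_B})-(o_I-o_{I_B})\mid\cF_z].
\]
All the functions $o$ and $\iota$ vanish off the event in~(\ref{dense}). The
Cauchy--Schwarz inequality and~(\ref{level}) therefore give
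\begin{equation}\label{inv}
\langle|o_I-v|\rangle+\langle|\hat\iota-o_I|\rangle\le\eps\lambda,
\qquad \eps=C\sqrt{B/m},
\end{equation}
with an absolute constant $C$.

\pt4 Let $\Phi$ be the measure $Q(\zeta)K_I(\zeta,\zeta')$, averaged over $I$
as in $\langle\cdot\rangle$. Its mass is at most $\lambda$. For $b\le y\le z$
put $R_y=Z_y(\zeta')/Z_y(\zeta)\ge1$, and let $R_*=\min_{b\le y<z}R_y$. We
show that $R_z$ is usually close to $1$. Consider the $\cF_z$-measurable
variable
\[
Y=\max_{b\le y<z}\Gamma_y-\max_{a'\le y<a}\Gamma_y .
\]
A jump of $K_I$ increases $Y$ by at least $\log R_*$. Call a child $I$
{\it high\/} if $M(I)\ge M(J)-U/\delta$. If $I$ is high, and is neither the
first high child nor one of the last two, then $|Y|\le U/\delta$. So
$\Phi[|Y(\zeta)|>U/\delta]\le12\delta\lambda$ by~(\ref{level}). Let $\bar Y$
be $Y$ truncated at $\pm(U/\delta+1)$. By~(\ref{inv}),
\[
\int\big(\bar Y(\zeta')-\bar Y(\zeta)\big)\,d\Phi
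=\langle(\hat\iota-o_I)\bar Y\rangle\le(U/\delta+1)\eps\lambda .
\]
The integrand is nonnegative. It is at least $\log(1+\delta)$ when
$|Y(\zeta)|\le U/\delta$ and $R_*>1+\delta$. For $m$ large it follows that
$\Phi[R_*>1+\delta]\le13\delta\lambda$.

By (M1), under $\Phi$ the common coordinates of $\zeta$ and $\zeta'$ after
$b$ are drawn from $Q$ conditioned on the past of $\zeta$. Since $Z_y$ is a
$P$-martingale, $R_y-1$ is a nonnegative supermartingale under $\Phi$.
Starting it at the first $y$ with $R_y\le1+\delta$, we get
$\Phi[R_*\le1+\delta,\ R_z>1.05]\le20\delta\lambda$. Thus
\begin{equation}\label{R}
\Phi[R_z>1.05]\le33\delta\lambda .
\end{equation}

\pt5 Delete from $K_I$ all jumps except those with $R_z\le1.05$,
$o_I(\zeta)\le1.05v$ and $\hat\iota(\zeta')\le1.05v$. By (\ref{inv})
and~(\ref{R}), the deleted $\Phi$-mass is at most
$33\delta\lambda+42\eps\lambda\le34\delta\lambda$. Divide what remains by
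$1.05^2v$ and call the result $\tilde K$. It depends only on the first $z$
coordinates. It satisfies (M2), because
\[
\hat\iota(\zeta')=\sum_\zeta\frac{P(\zeta)}{P(\zeta')}\,
\frac{K_I(\zeta,\zeta')}{R_z}.
\]
Call $I$ {\it ready\/} if $v>0$, the conditional deleted mass given $\cF_a$
is at most $v/10$, and $\max_{a'\le y<a}\Gamma_y\ge H$. This event belongs to
$\cF_a$. On it, the functions $\tilde o,\tilde\iota\le1$ of $\tilde K$ have
conditional mean at least $0.8$. The kernel $\tilde K^2$ satisfies (M2),
removes $2t$ ones, and has conditional mass
$E_Q[\tilde\iota\,\tilde o\mid\cF_a]\ge0.6\ge\beta/2$. Applying it in the
first ready block, with $\sigma=a$, gives a $(2t,H)$-move in each top block.

By (M3), $v\ge(\beta/2)E_Q[w_I\mid\cF_a]$. So the blocks that lose more than
$v/10$ contribute at most $680\delta\lambda/\beta$ to $\langle w_I\rangle$.
The condition on $\Gamma$ holds whenever an earlier child of $J$ contains an
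active small block, so its failure contributes at most $\delta\lambda$. The
discarded children account for at most $3\delta\lambda$. Hence
$\langle w_I{\bf1}\{I\mbox{ ready}\}\rangle\ge0.9\lambda$. As $w_I\le1$, this
proves (c).

\pt6 Apply the claim $k$ times, and let $s$ be the number of times that (b)
is used. Since $\Gamma\le0$ and $\lambda$ stays positive, $sUm\le A\log n$.
Thus $s\le8Ak(\log B)/U$. For $U$ large, the final state satisfies
\[
\lambda t\ge\frac\beta3\,1.8^{k-s}\delta^s\ge\frac\beta3\,1.5^k .
\]
Some block then has a move with $E_Qo\ge\beta\lambda/2$. For this move and
every $a\in\bbR$,
\[
t\,E_Qo=E_Q[(o-\iota)(|\zeta|-a)]\le E_Q\big||\zeta|-a\big| .
\]
Since $k$ is of order $\log n$, the lemma follows. \qed

\step3 We now find a down-set along the geodesic. Consider a particle that
starts at $z$ with first step $e$. Count how many times the pair of steps
$(-e,e)$ is repeated immediately afterwards. This number is geometric with
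ratio $q=(2d)^{-2}$, and it is independent of the walk with these pairs
deleted. Let $\zeta$ be its parity. The variables $\zeta$ of the different
particles are i.i.d.\ with $\bbP[\zeta=1]=q/(1+q)$. They are independent of
the remaining data $\mathcal D$, which consist of $\eta$, the reduced walks
and the integer parts of half the counts. The particle hits a site
$y\notin\{z,z+e\}$ at time $2\zeta+\bar t(y)$, where $\bar t(y)$ is determined
by $\mathcal D$.

Form a directed graph whose vertices are the occupied sites and the
particles. For each particle as above, put a {\it delay edge\/} of weight
$2\zeta$ from $z$ to the particle. Put an edge of weight $\bar t(y)$ from the
particle to each occupied $y\notin\{z,z+e\}$ that it visits. If $z+e$ is
occupied, put an edge of weight $1$ from $z$ to $z+e$. Then $T$ is the
distance in this graph. Give the edges independent uniform marks, which we
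include in $\mathcal D$, and select among shortest paths the one with the
least sum of marks. Subpaths of selected paths are selected. A selected path
stays selected if weights on it decrease or weights off it increase.

Let $x\in\bbZ^d$ and $N=\|x\|$, and let $\gamma$ be the selected path from
$0^*$ to $x^*$. The next proof is a modification argument in the style of van
den Berg and Kesten~\cite{BK2}.

\begin{lem}\label{ones}
There is $\eps>0$ such that, if $\psi(x)\le\eps N$ and $N$ is large, then the
expected number of delay edges of $\gamma$ with $\zeta=1$ is at least $cN$.
\end{lem}

\pf The functions $\psi$ and $\mu-\|\cdot\|$ are nonnegative. They have no
common zero other than $0$, because $h$ is unsaturated. So
$\psi(y)+\mu(y)-\|y\|\ge c_1\|y\|$ for some $c_1>0$. Take $\eps$ small and
then $L$ large. With probability $1-o(1)$, the chain of sites of $\gamma$
lasts at most $CN$, has excess at most $2\eps N$, and is $(\log N)^C$-short.
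Cut it into consecutive pieces, each ending at the first site at distance at
least $L$ from its start, and drop the remainder. The {\it length\/} of a
piece is the distance between its ends.

Let $\mathcal B_k(z)$ be the event that $z$ is occupied and one of the
following holds:
\begin{itemize}
\item some occupied $z'$ at distance $k$ from $z$ has
$|T(z,z')-\mu(z'-z)|>\eps k$;
\item some particle starting within distance $k$ of $z$ moves a distance
$k/2$ in at most $Ck$ steps.
\end{itemize}
This event depends on the sites within distance $Ck$ of $z$, and its
probability is at most $C_\eps e^{-k^\alpha}$. Call a piece of length $k$ from
$z$ {\it bad\/} if $\mathcal B_k(z)$ occurs. A piece that is not bad has length
at most $2L$, since otherwise its last link would cover more than $k/2$.
Among the bad pieces of length $k$, a fraction $(Ck)^{-d}$ have disjoint
witnesses. Lemma~\ref{animal} with $\phi=k^{-d-3}$ shows that, with
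probability $1-o(1)$, the bad pieces have total length at most
$CN\sum_{k\ge L}k^{-2}\le CN/L$.

A bad piece of length $k$ has excess at least $-Ck$, and any other piece has
excess at least $-\eps k$. A piece that is not bad and lasts at most $k+4$
has excess at least $c_1k/2$. Since the total excess is at most $2\eps N$,
the pieces of this last kind have total length at most $N/4$. Hence at least
$N/4L$ pieces go from some $z$ to some $z'$ with
\[
\|z'-z\|\le2L,\qquad T(z,z')\ge\|z'-z\|+5 .
\]

Fix $z$ and suppose that it starts such a piece. Resample the walk of the
first particle of $z$ after its first step $e$. With probability at least
$c_L$, the new walk makes the steps $(-e,e)$ once and then follows a shortest
lattice path to $z'$. It then has $\zeta=1$ and reaches $z'$ within time
$\|z'-z\|+4$. So $T^*(0,x)$ strictly decreases, and the new selected path must
use the delay edge of this particle. Resampling preserves the law, so summing
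over $z$ proves the lemma. \qed

\medskip
Condition on $\mathcal D$, on $\gamma$, and on the variables $\zeta$ off
$\gamma$. The variables $\zeta_1,\dots,\zeta_n$ on the successive delay edges
of $\gamma$ then have the law $Q$ of Step~2, where $\cC=\cC_\gamma$ is the
down-set of values for which $\gamma$ is selected. Also, $T^*(0,x)$ equals
$2|\zeta|$ plus a constant.

Call $\gamma$ {\it admissible\/} if it has at most $CN$ delay edges and stays
within distance $CN$ of the origin. By~(\ref{K1}), the other paths can be
neglected. For $y<n$ and $\theta>0$,
\begin{align*}
P[\cC_\gamma\cap\{\Gamma_y<\log\theta\}]&\le\theta\,Z_y(0)\,P[Z_y>0]\\
&=\theta\,P[(\zeta_{\le y},0)\in\cC_\gamma,\ (0,\zeta_{>y})\in\cC_\gamma].
\end{align*}
Let $z$ be the site where the $(y+1)$-th delay edge of $\gamma$ begins. If
$(\zeta_{\le y},0)\in\cC_\gamma$, then the part of $\gamma$ before $z$ is
selected for these weights. It remains selected when the later weights are
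raised to $\zeta_{>y}$. The same holds for the part after $z$. So on the last
event, $\gamma$ is the concatenation of the selected paths from $0^*$ to $z$
and from $z$ to $x^*$. In any realization, at most $CN^d$ admissible paths have
this form. Summing over $\gamma$ and taking $\theta=N^{-d-1}$, we obtain
\[
\bbP[\gamma\mbox{ is admissible},\ n>y,\ \Gamma_y<-(d+1)\log N]\le C/N .
\]

Together with Lemma~\ref{ones}, this shows that the expected number of $y$ with
$\zeta_{y+1}=1$ and $\Gamma_y\ge-(d+1)\log N$ is at least $cN$. This number is
at most $n\le CN$. So, with probability bounded away from $0$, the conditional
law $Q$ satisfies $n\ge cN$ and the hypothesis of Lemma~\ref{down}, with
$A=2(d+1)$ and a fixed $\beta$. Therefore $\bbE|T^*(0,x)-a|\ge N^c$ for all
$a$, whenever $\psi(x)\le\eps N$ and $N$ is large. This proves
Theorem~\ref{fluct}.

Combining this with~(\ref{mean}), which also covers the case
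$\psi(x)>\eps N$, we find $c_2\in(0,1)$ such that
\begin{equation}\label{poly}
\bbE X(a,b)_+\ge\|b-a\|^{c_2}\qquad\mbox{whenever $\|b-a\|$ is large.}
\end{equation}

\step4 In this step and the next we prove part (i) of Theorem~\ref{main}.
Suppose that the set $\partial\mu(u)$ of functionals supporting $\cA$ at some
$u\in F_h$ has more than one element. Replace $h$ by a point in the relative
interior of this compact convex set. This can only shrink $F_h$, so $h$ is
still unsaturated.

A line through $h$ meets the relative boundary of $\partial\mu(u)$ at two
points $h^\pm=h\pm c_\pm f$. Here $c_\pm>0$, and we normalize the linear
function $f$ so that $|f|\le\|\cdot\|$. There are vectors $w^\pm$ with
$f(w^\pm)=\pm1$ such that $h'\mapsto h'(w^\pm)$ is maximal on $\partial\mu(u)$
at $h^\pm$. This maximum is the derivative of $\mu$ at $u$ in the direction
$w^\pm$. Define $\psi^\pm$ and $X^\pm$ as in Step~1, with $h^\pm$ in place of
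$h$. Then~(\ref{mean}) holds for them, and
\begin{equation}\label{contact}
\psi^\pm(Lu+w^\pm)\to0\qquad\mbox{as }L\to\infty .
\end{equation}

Write $a\rel g b$ if $\|a^*-a\|$, $\|b^*-b\|$ and $|f(b-a)|$ are at most $g$,
and there is a chain from $a^*$ to $b^*$ that lies in the slab
$\{y:|f(y-a)|\le g\}$ and lasts at most $h(b-a)+g$. This event is determined by
the sites with $|f(y-a)|\le3g$, for $g$ large. It implies $X(a,b)\le g$. Also,
$a\rel g b\rel{g'}b'$ implies $a\rel{g+g'}b'$. For a compact set $S$, we write
$\cost S\le g$ if
\[
\bbP[\,0\rel g x\mbox{ and }-x\rel g0\mbox{ for all }x\in S\,]\ge1/2 .
\]

\begin{lem}\label{cost}
Fix $k$ and $m$, let $g\to\infty$, and suppose that $\cost S\le g$. With
constants that do not depend on $k$ or $m$, the following hold.
\begin{itemize}
\item[\rm(1)] $\|x\|\le g^{C_0}$ for all $x\in S$.
\item[\rm(2)] For any $a\in\bbR^d$, with probability at least $1-2^{-k}-o(1)$
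we have $a\rel{Ckg}a+x$ and $a-x\rel{Ckg}a$ for all $x\in S$.
\item[\rm(3)] If $\cost\{y_i\}\le g$ for $i\le m$, then
$\cost\bigcup_i(y_i+S)\le Cg\log2m$ and
$\cost\{y_1+\dots+y_m\}\le Cgm\log2m$.
\end{itemize}
\end{lem}

\pf The translates of the defining event by $\lfloor Cjgw^+\rfloor$,
$j\ge1$, are independent. Let $j^*$ be the first $j$ for which the translate
occurs. By Lemma~\ref{unif}, $X(0,x)\le Cj^*g+\rho(0)+\rho(x)$. So
$\bbE X(0,x)_+\le Cg$, and~(\ref{poly}) gives (1). With probability $1-o(1)$
we have $\rho\le g$ within distance $g^{C_0+1}$ of $a$. Any two points there at
distance $O(kg)$ are then related at level $O(kg)$, through a geodesic. Using
the first $k$ translates, shifted by $\lfloor a\rfloor$, we get (2). Part (3)
follows from (2), with $k$ of order $\log2m$. \qed

\medskip
A {\it cell\/} is a set $z+E$, where $E$ is a convex body symmetric about $0$.
Let $V(g)$ be the supremum of the volumes of cells of cost at most $g$. A ball
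of radius $cg$ about $0$ is such a cell, so $1\le V(g)\le g^C$ for large $g$.
The sequence $a_j=\log_2V(2^j)$ is nondecreasing and $O(j)$. By the weak type
maximal inequality, at most $CJ/C_1$ indices $j\in[J,2J]$ satisfy
$|a_{j+i}-a_j|>C_1|i|$ for some $|i|\le J/2$. Hence, for $C_1$ large, there is
a sequence of values $g\to\infty$ along which, for each fixed $i\in\bbZ$,
eventually
\begin{equation}\label{doubling}
2^{-C_1|i|}\le V(2^ig)/V(g)\le2^{C_1|i|} .
\end{equation}
Until the end of Step~5, $g$ runs along this sequence. For each $g$, fix a cell
$z+E$ of cost at most $g$ with volume $|E|\ge V(g)/2$. Let $\|\cdot\|_E$ be the
norm with unit ball $E$. Note that $|f|\le g$ on $E$.

\begin{lem}\label{cells}
There is a constant $m$ such that, for large $g$:
\begin{itemize}
\item[\rm(1)] There are no $x,y$ with $1\le\|x\|_E\le4$ and
$\cost\{y+jx\}\le g$ for all $j=0,\dots,m$.
\item[\rm(2)] $E$ contains the ball of radius $cg$ about $0$.
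\item[\rm(3)] For each fixed $\kappa=2^{-i}$, $i\ge1$, there is $z_\kappa$ with
$\cost(z_\kappa+\eps E)\le\kappa g$, where $\eps=c\kappa^{C_1}$.
\end{itemize}
\end{lem}

\pf The set $2z+\frac32E$ is covered by $5^d$ translates $y+z+E$ with
$y\in z+E$. Three applications of Lemma~\ref{cost}(3) show that some translate
of $3E$ has cost at most $Cg$. If $x,y$ are as in (1), then $E+[0,m]x$ is
covered by the sets $jx+3E$. So one of its translates is a cell of cost at most
$Cg\log m$ and volume at least $m|E|/2$. For large $m$ this
contradicts~(\ref{doubling}), which proves (1).

By (1), every cell $z'+E'$ of cost at most $g$ has $E'\subset mE$. This gives
(2). By~(\ref{doubling}) there is a cell $z_\kappa+E'$ of cost at most
$\kappa g$ with $|E'|\ge\kappa^{C_1}|E|/2$. If $E'$ misses a point of $\eps E$,
then it lies in a symmetric slab whose width is at most $\eps$ times that of
$E$. In that case $|E'|\le Cm^d\eps|E|$. This gives (3). \qed

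\step5 We now contradict Lemma~\ref{cells}(1). In this step ``short'' means
$g^{1/2}$-short. For given $\kappa$, any translate of $3E$ is covered by
$\Lambda\le C\kappa^{-dC_1}$ translates of $\frac\eps2E$.

\begin{lem}\label{nogain}
Fix $\theta>0$ and a sign. Uniformly in $a$, the probability that $a+3E$ contains
a short chain with $h^\pm$-gain at least $\theta g$ tends to $0$.
\end{lem}

\pf Take the sign $+$; the other case is the same, with $w^-$. Suppose that the
probability is at least $\pi>0$ along a subsequence. Then there are $a_1,a_2$
such that, with probability at least $\pi'=\pi/\Lambda^2$, such a chain goes from
$a_1+\eps E$ to $a_2+\eps E$. Put $b_1=a_1-z_\kappa$, $b_2=a_2+z_\kappa$ and
$k=\lceil\log_2(8/\pi')\rceil$. By Lemma~\ref{cost}(2), outside an event of
probability $\pi'/2$, the point $b_1$ is related to all of $a_1+\eps E$, and all
of $a_2+\eps E$ is related to $b_2$, at level $Ck\kappa g$. Since $k\kappa\to0$ as
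$\kappa\to0$, we can fix $\kappa$ so that the following holds. There is an event
of probability at least $\pi'/2$, determined by the sites with $|f(y-a)|\le Cg$,
on which $X^+(b_1,b_2)\le-\theta g/2$.

Its translates by $y_j=\lfloor Cjgw^+\rfloor$, $j\ge1$, are independent. Let $j^*$
be the first $j$ for which the translate occurs. For constants $K$ and $L$, put
$s=b_1-Lgu$ and $s'=b_2+Lgu+y_K$. Going through the translate $j^*$ and using
Lemma~\ref{unif}, we get
\[
\bbE X^+(s,s')\le-\frac{\theta g}2
+\bbE\big[\psi^+(Lgu+y_{j^*})+\psi^+(Lgu+y_K-y_{j^*})\big]+o(g).
\]
By~(\ref{contact}), if $L$ is large in terms of $K$, the quantity in brackets is
at most $\theta g/8+Cg(j^*-K)_+$. Choose $K$ so that
$C\,\bbE(j^*-K)_+\le\theta/8$. Then $\bbE X^+(s,s')\le-\theta g/4+o(g)$, which
contradicts~(\ref{mean}). \qed

\medskip
Take a geodesic from $0^*$ to $(Ru)^*$, where $R=g^{8C_0+8}$. With probability
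$1-o(1)$ it is short, and its $h^+$- and $h^-$-excesses are at most $CR^{7/8}$.
Cut it into disjoint pieces. Each piece begins at the site $y$ that follows the
preceding piece, and is the longest stretch that stays in $y+2E$. The number $n$
of pieces satisfies $n\ge cRg^{-C_0}\ge R^{7/8}$. Every piece but the last has a
displacement of $E$-norm between $3/2$ and $2$, by Lemma~\ref{cells}(2).

By John's theorem there is a parallelepiped $\Pi$ centred at $0$ with
$\Pi\subset E\subset C\Pi$. Tile $\bbR^d$ by translates of $\Pi$, indexed by
$\bbZ^d$. A piece lies in $a+3E$, where $a$ is the centre of the tile containing
its first site. The indices of consecutive pieces differ by at most $C$.

Let $G_i\ge0$ be the largest $h^+$- or $h^-$-gain of a subchain of the $i$-th
piece. By~(\ref{split}) and Lemmas~\ref{animal} and~\ref{nogain}, for each
$\theta>0$ we have $\sum G_i\le6\theta gn$ with probability $1-o(1)$. The
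$h^\pm$-excesses of the pieces add up to at most $Cg^{1/2}n$. The $h^\pm$-excess
of a subchain lies between $-G_i$ and that of its piece plus $2G_i$. So, if $O_i$
is the largest absolute value of the $h^\pm$-excess of a subchain of the $i$-th
piece, then
\[
\sum_iO_i=o(gn)\qquad\mbox{in probability.}
\]
The $h$-excess of a subchain is a convex combination of its two $h^\pm$-excesses.
Their difference is $c_++c_-$ times the increment of $f$ along it.

Fix a small $\kappa$, and then a much smaller $\theta$. With probability
$1-o(1)$, at least half of the pieces have excess at most $\theta g$ and
oscillation of $f$ at most $\theta g$. Also, the integer parts of
$f/(\theta g)$ at the first sites of the pieces have total variation at most
$2n$. Apply Lemma~\ref{animal} in $\bbZ^{d+1}$, with the tile index and this
integer as coordinates. It yields $\pi_0>0$, independent of $\kappa$ and $\theta$,
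a point $a$ and a slab of $f$-width $3\theta g$, with the following property.
With probability at least $\pi_0$, the intersection of $a+3E$ with the slab
contains a short chain with excess at most $\theta g$ and displacement of
$E$-norm in $[3/2,2]$.

Hence there are $a_1,a_2$ such that, with probability at least
$\pi_0/\Lambda^2$, such a chain goes from $a_1+\frac\eps2E$ to
$a_2+\frac\eps2E$. The vector $x=a_2-a_1$ satisfies $1\le\|x\|_E\le4$. Take
$\lceil3\Lambda^2/\pi_0\rceil$ translates of this event, by the vectors
$\lfloor Cj\theta gw^+\rfloor$. They are independent, so one of them occurs with
probability at least $0.9$. If $\theta$ is small enough, all these vectors lie in
$\frac\eps2E$, by Lemma~\ref{cells}(2). Joining the ends of the chain by
Lemma~\ref{cost}(2), we get
\[
\bbP[\,a_1-z_\kappa\rel{C\kappa g}a_2+z_\kappa\,]\ge0.8,
\]
with $C$ independent of $\kappa$. Translate this event by lattice vectors so that
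it starts, or ends, within bounded distance of $0$. It follows that
$\cost\{x+2z_\kappa\}\le C\kappa g$. Also $\cost\{2z_\kappa\}\le C\kappa g$. By
Lemma~\ref{cost}(3),
\[
\cost\{2mz_\kappa+jx\}\le C\kappa gm\log2m\le g,\qquad j=0,\dots,m,
\]
once $\kappa$ is small. This contradicts Lemma~\ref{cells}(1) and proves
part (i).

\step6 It remains to prove part (ii). Suppose that $F_h$ has dimension $d-1$. It
then contains linearly independent extreme points $u_1,\dots,u_d$ of $\cA$. Let
$W_r$ be the set of vectors $\sum x_iu_i$ with all $x_i\in[r,2r]$. Take
$p=4d/c_2$, and let $D(r)$ be the supremum over $a\in\bbR^d$ of the $L^p$ norms of
\[
\sup_{x\in W_r}X(a,a+x)_+\qquad\mbox{and}\qquad\sup_{x\in W_r}X(a-x,a)_+ .
\]
By~(\ref{poly}), $D(r)\ge r^{c_2}$ for large $r$. We show that, for each large
integer $K$ and all $r\ge r_K$,
\begin{equation}\label{slow}
D(Kr)\le CK^{d/p}D(r),
\end{equation}
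with $C$ independent of $K$. For $K$ large the factor is at most $K^{c_2/2}$, so
iterating~(\ref{slow}) gives a contradiction. Write $D=D(r)$, and let ``short''
mean $r^{c_2/2}$-short.

\begin{lem}\label{tube}
For each $K$ there is $\pi>0$ such that the following holds for every
$\theta>0$, all large $r$, all $s\in[r,2Kr]$, all $a$ and all $i$. With
probability at least $\pi$, there is a chain of excess at most $D$ that stays
within $\theta r$ of the segment $[a,a+su_i]$, starts within $\theta r$ of $a$,
and ends within $\theta r$ of $a+su_i$.
\end{lem}

\pf Let $G\ge0$ be the largest gain of a short chain in a given ball of radius
$CKr$. For some integer $k_0=k_0(K)$, the ball lies in $a_-+W_{k_0r}$ and in
$a_+-W_{k_0r}$ for suitable $a_\pm$. Concatenation and a union bound give
$D(k_0r)\le C_KD$. By~(\ref{mean}),
\[
-C\le\bbE X(a_-,a_+)\le2D(k_0r)-\bbE G .
\]
So $\bbP[G\ge t_0]\le1/2$ for $t_0=C_KD$. By~(\ref{split}) and the
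van den Berg--Kesten--Reimer inequality, $\bbP[G\ge2kt_0]\le2^{-k}$ for all $k$.

Take a geodesic from $0^*$ to $(r^9u_i)^*$. Let its $j$-th piece consist of the
sites reached during the time interval $[js,(j+1)s)$, and let $n$ be the number
of complete pieces. The following statements hold with probability $1-o(1)$. By
Lemma~\ref{unif}, the geodesic is short and the excesses of the pieces add up to
at most $o(D)n$. Put $t=2kt_0$. By~(\ref{split}) and Lemma~\ref{animal}, the
pieces with gain at least $2t$ have total gain at most $Ct2^{-k/d}n$. This is at
most $Dn/4$ for a suitable $k=k(K)$. If $\phi$ is the fraction of pieces with
excess at most $D$, then
\[
o(D)\ge(1-\phi)D-2t\phi-D/4 .
\]
So $\phi\ge\phi_K>0$.

Fix $\delta>0$. By Lemma~\ref{unif}, the increments of the geodesic over
consecutive time intervals of length $\delta s$, divided by $\delta s$, lie within
$o(1)$ of $\cA$. Their average is $u_i+o(1)$. Since $u_i$ is an extreme point of
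$\cA$, their average distance to $u_i$ tends to $0$. As $\delta$ is arbitrary,
the maximal deviations of the pieces from uniform motion with velocity $u_i$ add
up to $o(rn)$.

Index the $j$-th piece, with first site $y_j$, by $j$ and by the integer part of
$(y_j-jsu_i)/(c\theta r)$. These indices in $\bbZ^{d+1}$ have total variation at
most $Cn$, with $C$ independent of $\theta$. At least $\phi_Kn/2$ pieces have
excess at most $D$ and deviation at most $c\theta r$. By Lemma~\ref{animal}, the
event in the statement, with $\theta/2$ in place of $\theta$, has probability at
least $c\phi_K^{d+1}$ for some $a$. A lattice translation gives the result for
every $a$. \qed

\medskip
The set $W_{Kr}$ is covered by $K^d$ translates $y+W_r$ with
$y\in W_{(K-1)r}$. So~(\ref{slow}) follows once we show, for such
$y=\sum y_iu_i$ and all $a$, that
\begin{equation}\label{road}
\|X(a,a+y)_+\|_{L^p}\le CD .
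\end{equation}
Put $e=\frac32r\sum u_i$ and $s_i=y_i-3dr$. Define $b_0=a$ and
$b_i=b_{i-1}+2e+s_iu_i$, so that $b_d=a+y$. For each $i$, try the event of
Lemma~\ref{tube} in $k$ disjoint tubes, around translates of the segment
$[b_{i-1}+e,\,b_i-e]$. Choose $k$ so that $d(1-\pi)^k\le K^{-p}$. Then choose
$\theta$ so small that the tubes fit with all their starting regions in
$b_{i-1}+W_r$ and all their end regions in $b_i-W_r$. Let $\mathcal N$ be the event
that, for some $i$, all $k$ trials fail. Then $\bbP[\mathcal N]\le K^{-p}$, and
$\mathcal N$ depends only on the sites in the tubes. Off $\mathcal N$ we pass
through the successful chains, so
$\|X(a,a+y)_+{\bf1}_{\mathcal N^c}\|_{L^p}\le3dD$.

On $\mathcal N$ we go from $a$ to $a+y$ in $K-1$ equal steps, each of which lies in
$W_r$. For a step from $b$ to $b'$, replace $X(b,b')$ by $0$ unless $\|b^*-b\|$,
$\|b'^*-b'\|$ and $T^*(b,b')$ are all at most $Cr$. By Lemma~\ref{unif}, this
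changes it by at most $1$ in $L^p$. The new variable depends only on the sites
within distance $Cr$ of $b$. The angle between $y$ and each $u_i$ is bounded below,
so all but $C$ of the steps are then independent of $\mathcal N$. Hence
\[
\|X(a,a+y)_+{\bf1}_{\mathcal N}\|_{L^p}\le CD+K\,\bbP[\mathcal N]^{1/p}D+K\le CD
\]
for large $r$. This proves~(\ref{road}) and completes the proof of
Theorem~\ref{main}. \qed

\medskip
\noindent{\it Proof of Theorem~\ref{bern}.}
Let $\ell(x)$ be the sum of the coordinates of $x$. Give a particle at $x$ the
weight $e^{\theta\ell(x)}$, and let $w_n$ be the expected total weight of the
active particles at time $n$. One step multiplies the expected weight of a
particle by $\cosh\theta$. If $\bbE\eta(0)<1$, it follows that
$w_{n+1}\le(1+\bbE\eta(0))(\cosh\theta)\,w_n$.

Suppose instead that $\eta\le1$, and attribute each awakened particle to one of
the particles that woke it. After one step, a particle has produced at most one
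more, at the same site. These two wake at most one particle each in the next
step, and at most one in total if they make the same jump. Therefore
$w_{n+2}\le(4-\frac1{2d})(\cosh\theta)^2w_n$.

In both cases, for large $\theta$ there is $\lambda<1$ with
$w_n\le C(\lambda e^\theta)^n$. By Markov's inequality and the Borel--Cantelli
lemma, $\ell\le1-c$ on $\cA$. The symmetries of the lattice then give
$\cA\subset(1-c)\fD$. So every supporting functional is unsaturated, and
Theorem~\ref{main} applies at every boundary point. A convex body with a unique
supporting hyperplane at each boundary point has a $C^1$ boundary. For $d=2$,
part (ii) says that every face is a point. \qed

\section{Remarks about what remains open}
For $d\ge3$ we have not proved strict convexity. Theorem~\ref{main} excludes
corners of every kind, but it allows flat faces of dimension between $1$ and
$d-2$. The obstacle is the spare route at the end of Step~6, which needs an open
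cone of directions on which $\psi$ vanishes.

We also prove nothing about faces that meet $\partial\fD$. In such directions a
geodesic may contain almost no delays, so Lemma~\ref{ones} is not available. The
exponent in Theorem~\ref{fluct} is very small, and we have not tried to improve
it. Finally, the continuous time model of~\cite{RS} is not treated here.

\end{document}
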